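\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lmax}{\lambda^{\max}_k}
\newcommand{\lmin}{\lambda^{\min}_k}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Compressed Sensing:\\ How good can a restricted isometry be?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The restricted isometry property (RIP) asks that an $n\times N$ matrix nearly preserve the length of every vector with $k$ nonzero entries. Gaussian matrices achieve this with a number of rows of the optimal order $k\log(N/k)$. The known lower bounds leave room for a designed matrix to do better by a large factor.

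We prove that no matrix does better. When $N/k\to\infty$ and $k$ is at least polylogarithmic in $N/k$, the fewest rows with which any real matrix can have RIP constant $R$ is
\[
\frac{2+o(1)}{\lambda-1-\log\lambda}\;k\log(N/k),\qquad \lambda=\frac{1-R}{2R}\log\frac{1+R}{1-R},
\]
and rescaled Gaussian matrices attain it. Among matrices with unit columns and bounded upper constant, they minimize the upper and lower RIP constants simultaneously. The bounds of Blanchard, Cartis and Tanner are therefore asymptotically the best possible for any such matrix as $n/N\to0$.

The method also applies directly to $\ell^1$-minimization. For every matrix, recovery of all $k$-sparse vectors with bounded noise amplification requires $5.17\,k\log(N/k)$ measurements. Gaussian matrices succeed with $5.44\,k\log(N/k)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

How close to orthogonal can $N$ unit vectors in $\RR^n$ be when $N$ is much larger than $n$? If the vectors are examined two at a time, design beats chance. Algebraic constructions give $n^{3/2}$ vectors with inner products at most $2/\sqrt n$ \cite{DeVore}, within a constant factor of the Welch bound \cite{Welch}. Random vectors lose a further factor of order $\sqrt{\log n}$. Does design keep an advantage when the vectors are examined $k$ at a time, with $k$ large?

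This is the encoder design problem of compressed sensing. The vectors are the columns of an $n\times N$ matrix $A$. A signal $x$ that is $k$-sparse, meaning that it has at most $k$ nonzero entries, is to be recovered from $Ax$. The standard measure of the quality of $A$ is due to Cand\`es and Tao \cite{CT}. Below, all matrices are real, logarithms are natural, and $\|\cdot\|$ is the Euclidean norm or the corresponding operator norm.

\begin{definition}[RIP constants]
Let $\lmin(A)$ and $\lmax(A)$ be the minimum and maximum of $\|Ax\|^2$ over $k$-sparse unit vectors $x$. The \emph{RIP constant} of order $k$ is
\[
R_k(A):=\max\{1-\lmin(A),\ \lmax(A)-1\}.
\]
If $A$ has unit columns, its \emph{asymmetric RIP constants} are $L_k(A):=1-\lmin(A)$ and $U_k(A):=\lmax(A)-1$. We write $n^*(k,N,R)$ for the least $n$ such that some $n\times N$ matrix has $R_k(A)\le R$.
\end{definition}

Blanchard, Cartis and Tanner \cite{BCT} argued that these constants should be known numerically, since they determine how much undersampling an RIP theorem permits. For Gaussian matrices with $n/N\to\delta$ and $k/n\to\rho$ they proved upper bounds $\mathcal L(\delta,\rho)$ and $\mathcal U(\delta,\rho)$ on $L_k$ and $U_k$, and noted that no better bounds were known for any ensemble. Bah and Tanner refined these bounds and expanded them for small $\delta$ and $\rho$ \cite{BT1,BT2}. For fixed $k$, a sharp threshold for Gaussian matrices has recently been found \cite{DJPY}.

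Much less is known about arbitrary matrices. Packing arguments show that $n^*$ has order $k\log(N/k)$ for fixed $R$, and a trace argument shows that $n^*$ is at least of order $\min\{N,k/R^2\}$; see \cite[Chapters 6 and 10]{FR} and, for related results, \cite{DIPW,FPRU,LN,SB}. These bounds are numerically far from the Gaussian ones. For $R=1/2$, the packing bound in \cite{DDEK} is about $0.14\,k\log(N/k)$, while the Gaussian upper bound is about $13.5\,k\log(N/k)$. We close this gap in the following regime.

\begin{definition}[High-undersampling asymptotic]\label{def:load}
Put $\Lambda:=\log(N/k)$. A sequence of pairs $(k,N)$ is \emph{admissible} if $\Lambda\to\infty$ and $k\ge\Lambda^{24}$. A sequence of triples $(k,n,N)$ has \emph{load} $\gamma\in(0,\infty)$ if $(k,N)$ is admissible and $k\Lambda/n\to\gamma$.
\end{definition}

This includes $k=N^a$ for every $a\in(0,1)$. It also includes the proportional-growth asymptotic of \cite{BCT} followed by the limit $\delta\to0$. The paper has three goals:
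\begin{itemize}
\item to find the best RIP constants that any matrix can have at a given load;
\item to deduce the exact number of measurements at which RIP criteria for $\ell^1$-minimization can be met;
\item to bound what $\ell^1$-minimization itself can achieve, however the matrix is chosen.
\end{itemize}

Section~\ref{sec:bounds} shows that Gaussian matrices are asymptotically optimal. The result plays the role for the RIP that the Alon--Boppana theorem \cite{Nilli} plays for expander graphs. Its proof builds a badly distorted sparse vector for any given matrix, one coordinate at a time. Section~\ref{sec:under} derives the consequences for undersampling and lists what remains open.

\section{Bounds on RIP for Arbitrary Matrices}\label{sec:bounds}

All of our constants come from the large deviation rate of a chi-square variable.

\begin{definition}[Optimal RIP bounds]
Let $\psi(\lambda):=\frac12(\lambda-1-\log\lambda)$. For $\gamma>0$, let $\lambda_-(\gamma)<1<\lambda_+(\gamma)$ be the two solutions of $\psi(\lambda)=\gamma$. For $R\in(0,1)$ put
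\[
\kappa:=\frac{1+R}{1-R},\qquad \gamma^*(R):=\psi\Big(\frac{\log\kappa}{\kappa-1}\Big).
\]
\end{definition}

The ratio $\lambda_+(\gamma)/\lambda_-(\gamma)$ is continuous and strictly increasing in $\gamma$. Since $\psi(\lambda)=\psi(\kappa\lambda)$ exactly when $\lambda=\log\kappa/(\kappa-1)$, this ratio equals $\kappa$ at $\gamma=\gamma^*(R)$.

We call $A$ \emph{Gaussian} if its entries are independent $\mathcal N(0,1/n)$ variables. The following is the familiar union bound, in the limiting form of \cite{BCT,BT2}.

\begin{proposition}\label{prop:gauss}
Let $(k,n,N)$ have load $\gamma$, let $A$ be Gaussian, and fix $\e>0$. With probability tending to one,
\[
\lambda_-(\gamma)-\e\le\lmin(A)\le\lmax(A)\le\lambda_+(\gamma)+\e .
\]
The same holds after the columns of $A$ are normalized.
\end{proposition}

\begin{proof}
For a fixed unit vector $x$, Chernoff's bound gives $\Prob(\|Ax\|^2\ge\lambda)\le e^{-n\psi(\lambda)}$ for $\lambda>1$, and the same bound for $\Prob(\|Ax\|^2\le\lambda)$ for $\lambda<1$. For fixed $\eta\in(0,1)$, take an $\eta$-net of the unit sphere on each support of size $k$. Together the nets have at most $\binom Nk(3/\eta)^k=e^{(\gamma+o(1))n}$ points. So with probability tending to one, $\|Ax\|^2\in[\lambda_--\eta,\lambda_++\eta]$ at every net point. Passing from the nets to the spheres changes the extremes of $\|Ax\|$ by $O(\eta)$. Finally, $\log N=o(n)$, so with probability tending to one all column norms are $1+o(1)$.
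\end{proof}

Our main result is the matching converse. It involves no randomness.

\begin{theorem}[Optimality of the Gaussian bounds]\label{thm:main}
Let $(k,n,N)$ have load $\gamma$, and let $A$ be any sequence of $n\times N$ matrices with unit columns. Then
\[
\liminf\lmax(A)\ge\lambda_+(\gamma).
\]
If $\lmax(A)$ is bounded along the sequence, then also
\[
\limsup\lmin(A)\le\lambda_-(\gamma).
\]
\end{theorem}

For the symmetric constant, no normalization of the columns is needed.

\begin{corollary}[The least number of rows]\label{cor:rows}
For fixed $R\in(0,1)$ and admissible $(k,N)$,
\[
n^*(k,N,R)=\frac{1+o(1)}{\gamma^*(R)}\;k\log(N/k).
\]
\end{corollary}

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$R$ & $1/3$ & $\sqrt2-1$ & $1/2$ & $1/\sqrt2$ & $\sqrt{2/3}$\\
\hline
$1/\gamma^*(R)$ & $33.52$ & $20.82$ & $13.48$ & $5.37$ & $3.26$\\
\hline
\end{tabular}
\caption{The optimal number of rows, in units of $k\log(N/k)$.}
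\end{table}

\begin{corollary}[Proportional growth]\label{cor:bct}
Fix $\gamma,\e>0$. For every sufficiently small $\delta>0$ the following holds with $\rho=\gamma/\log(1/\delta)$. If $n/N\to\delta$ and $k/n\to\rho$, then for all large $n$ every $n\times N$ matrix $A$ with unit columns satisfies $U_k(A)\ge\mathcal U(\delta,\rho)-\e$. If $U_k(A)\le1/\e$, it also satisfies $L_k(A)\ge\mathcal L(\delta,\rho)-\e$.
\end{corollary}

As $R\to0$ we have $1/\gamma^*(R)\sim4/R^2$. A separate and much simpler argument shows that this order persists when $R$ is allowed to depend on $k$ and $N$.

\begin{theorem}[Small RIP constants]\label{thm:small}
There is an absolute constant $c>0$ such that, for $2\le k\le N/2$ and $0<R\le1/2$,
\[
n^*(k,N,R)\ge c\,\min\Big\{N,\ \frac{k\min\{k,\Lambda\}}{R^2}\Big\}.
\]
\end{theorem}

\begin{remark}\label{rem:small}
The identity matrix and Gaussian matrices \cite[Chapter 9]{FR} give $n^*=O(\min\{N,k\Lambda/R^2\})$. So Theorem~\ref{thm:small} determines the order of $n^*$ whenever $k\ge\Lambda$. Some lower bound on $k$ is needed both for this conclusion and in Theorem~\ref{thm:main}. The matrices of \cite{DeVore} mentioned in the introduction have $R_k\le2k/\sqrt n$, which is far below $\sqrt{k\Lambda/n}$ when $k=o(\Lambda)$.
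\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

If $A$ is Gaussian and $y$ is a fixed unit vector, then many more than $k$ columns have inner product close to $\sqrt{2\Lambda/n}$ with $y$. This suggests adding columns one at a time, each correlated to that degree with the current sum. Greedy procedures of this kind have been analyzed for Gaussian matrices in \cite{GL,VST}, and an incremental algorithm from spin glass theory has been applied to deterministic locally treelike graphs in \cite{EMS}. We show that with suitable coefficients the greedy procedure reaches $\lambda_\pm(\gamma)$ exactly.

The main difficulty is to show that the required columns exist in an arbitrary matrix, when the current sum is itself built from that matrix. We do this by drawing each new column from a probability measure that has been tilted slightly after every earlier draw. The tilts are a discrete form of Eldan's stochastic localization \cite{Eldan,CE}, driven here by the sampled columns. The outcome is that $A$ can imitate a whole class of triangular matrices.

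\begin{proposition}[Triangular models]\label{prop:model}
Let $(k,n,N)$ have load $\gamma$, and let $A$ have unit columns with $\lmax(A)=O(1)$. Fix $T\ge1$ and $0<\beta<\sqrt{2\gamma}$, and put $K=\lfloor Tk\rfloor$. Let $V$ be a strictly upper triangular $K\times K$ matrix whose entries are $O(1/k)$ and whose columns have norm at most $\beta/\sqrt k$. Let $c\in\RR^K$ have entries $O(1)$.

Then there are random indices $j_1,\dots,j_K$ and random signs $s_1,\dots,s_K$ such that $x=\sum_tc_ts_te_{j_t}$ satisfies
\begin{equation}\label{eq:model}
\big(\EE\|Ax\|^2\big)^{1/2}=\|(I+V)c\|+o(\sqrt k),
\end{equation}
and the expected number of pairs $i<t$ with $j_i=j_t$ is $o(k)$.
\end{proposition}

We prove the proposition first and then choose $V$ and $c$.

\subsubsection{Preparing the columns}

Only $\log(N/k)$ matters, so we may discard all but a constant fraction of the columns $a_1,\dots,a_N$. The next lemma is a variant of outlier removal \cite{DV}.

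\begin{lemma}\label{lem:white}
For $0<\eta\le1/3$ there is $c_\eta>0$ with the following property. If $A$ has unit columns and $c_\eta N\ge k$, then there are a set $J$ of at least $c_\eta N$ indices and a symmetric matrix $M$ such that
\[
M\succeq\eta I,\qquad \tr M\le(1+3\eta)n,\qquad \|M\|\le1+2n\lmax(A)/k,
\]
and the vectors $z_j=M^{-1/2}a_j$ satisfy
\[
\|z_j\|\le1\quad(j\in J),\qquad \frac1{|J|}\sum_{j\in J}z_jz_j^T\preceq\frac In .
\]
\end{lemma}

\begin{proof}
For a nonempty index set $S$ let $M_S=\eta I+\frac n{|S|}\sum_{j\in S}a_ja_j^T$. The numbers $p_j=a_j^TM_S^{-1}a_j$ have average $\bar p\le1$ over $S$. Let $J=\{j\in S:p_j\le1+\eta\}$. By Markov's inequality, $|J|\ge\eta|S|/(1+\eta)$.

Suppose that $|J|<(1-\eta)|S|$. Each index in $S\setminus J$ has $p_j>\bar p+\eta$, so the average of $p_j$ over $J$ is at most $\bar p-\eta^2$. By concavity of $\log\det$,
\[
\log\det M_J\le\log\det M_S+\tr\big(M_S^{-1}(M_J-M_S)\big)\le\log\det M_S-n\eta^2 .
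\]
In this case replace $S$ by $J$ and repeat, having started from $S=\{1,\dots,N\}$. We always have $n\log\eta\le\log\det M_S\le n\log(1+\eta)$. So the process stops after at most $\eta^{-2}\log(1+1/\eta)$ replacements, with $|J|\ge(1-\eta)|S|\ge c_\eta N$.

Put $M=M_S/(1-\eta)$. Then $\|z_j\|^2\le1-\eta^2$ on $J$, and $\frac n{|J|}\sum_Ja_ja_j^T\preceq M$, and $\tr M=n(1+\eta)/(1-\eta)$. Finally, for a unit vector $y$, the average of $\ip{a_j}y^2$ over $S$ is at most the average of its $k$ largest values, hence at most $\lmax(A)/k$. This gives the bound on $\|M\|$.
\end{proof}

Assume the hypotheses of Proposition~\ref{prop:model}, fix $\eta$, and apply the lemma. We take $n$ large throughout. Implied constants may depend on $\eta,\gamma,\beta,T$ and the bounds in the hypotheses. They are uniform in all indices and all random outcomes. In particular $n\asymp k\Lambda$ and $\|M\|=O(\Lambda)$.

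Let $\Omega=\{\pm1\}\times J$, and let $\pi$ be the uniform probability measure on $\Omega$. For $\om=(s,j)$ put $a_\om=sa_j$ and $z_\om=sz_j$. For a measure $\sigma$ on $\Omega$ define
\[
b(\sigma)=\sum_\om\sigma(\om)z_\om,\qquad C(\sigma)=\sum_\om\sigma(\om)z_\om z_\om^T .
\]
Thus $b(\pi)=0$ and $C(\pi)\preceq I/n$. By the Cauchy--Schwarz inequality, every function $f$ on $\Omega$ satisfies
\begin{equation}\label{eq:synth}
\Big\|\sum_\om\sigma(\om)f(\om)z_\om\Big\|^2\le\|C(\sigma)\|\sum_\om\sigma(\om)f(\om)^2 .
\end{equation}
Set $\theta=1/(k\Lambda^{24})$, so that
\begin{equation}\label{eq:theta}
k^{-2}\le\theta,\qquad \log(|\Omega|\theta)=(1-o(1))\Lambda .
\end{equation}
Call $\sigma$ \emph{diffuse} if $\sigma(\Omega)\le1$ and $\sigma(\om)\le2\theta$ for all $\om$.

\begin{lemma}\label{lem:diffuse}
If $\sigma$ is diffuse and $\|y\|\le1$, then
\begin{gather}
\|C(\sigma)\|=O(1/k),\qquad \|C(\sigma)\|_F^2=O(\sigma(\Omega)/k),\label{eq:op}\\
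\sum_\om\sigma(\om)\ip{z_\om}y^4=O(\theta),\qquad
\sum_{\om:\,|\ip{z_\om}y|>\Lambda^{-2}}\sigma(\om)\ip{z_\om}y^2=O(\theta).\label{eq:tails}
\end{gather}
\end{lemma}

\begin{proof}
The $k$ largest of the numbers $\ip{z_\om}y^2$ have sum at most $B:=2\lmax(A)/\eta$. Each of the others is therefore at most $B/k$, which is less than $\Lambda^{-4}$. Splitting each sum accordingly gives $y^TC(\sigma)y\le2\theta B+B/k$. It also bounds the two sums in \eqref{eq:tails} by $2\theta B^2+B^2/k^2$ and $2\theta B$. Lastly, $\|C(\sigma)\|_F^2\le\|C(\sigma)\|\tr C(\sigma)$ and $\tr C(\sigma)\le\sigma(\Omega)$.
\end{proof}

\subsubsection{The sampling scheme}

Let $g(\om,\om')=\ip{z_\om}{z_{\om'}}$, and let $\tilde g=g\,1_{\{|g|\le\Lambda^{-2}\}}$ be its truncation. Let $\sigma\ne0$ be a diffuse measure and $\mu$ a diffuse probability measure. Write $P$ for the operation that centers a kernel in its first variable with respect to $\sigma/\sigma(\Omega)$ and in its second with respect to $\mu$. This is an orthogonal projection in $L^2(\sigma\otimes\mu)$. Define $D_{\sigma,\mu}=P\tilde g$, and $D_{0,\mu}=0$. Then $|D_{\sigma,\mu}|\le4\Lambda^{-2}$, and
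\begin{equation}\label{eq:D}
D_{\sigma,\mu}(\om,\om')=\ip{z_\om}{z_{\om'}-b(\mu)}+f_{\sigma,\mu}(\om,\om'),\qquad
\|f_{\sigma,\mu}\|^2_{L^2(\sigma\otimes\mu)}=O(\theta).
\end{equation}
To verify the estimate for $\sigma\ne0$, write
\[
f_{\sigma,\mu}=P(\tilde g-g)-\frac{\ip{b(\sigma)}{z_{\om'}-b(\mu)}}{\sigma(\Omega)} .
\]
The first term has squared norm $O(\theta)$ by \eqref{eq:tails}. By \eqref{eq:synth}, the second has squared norm at most $\|C(\mu)\|\,\|b(\sigma)\|^2/\sigma(\Omega)\le\|C(\mu)\|\,\|C(\sigma)\|=O(k^{-2})$.

Put $\alpha_{it}=nV_{it}$, so that $\alpha_{it}=O(\Lambda)$. For each $t\le K$ we construct measures $\nu_{0,t},\dots,\nu_{t-1,t}$, starting from $\nu_{0,t}=\pi$. The last of these, $\mu_t:=\nu_{t-1,t}$, is the conditional law of the $t$th draw. An atom of $\nu_{i,t}$ is \emph{active} if its weight is at most $\theta$, and \emph{frozen} otherwise. Step $i=1,\dots,K$ is as follows.
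\begin{enumerate}
\item Draw $\om_i=(s_i,j_i)$ from $\mu_i$.
\item For each $t>i$, let $\sigma_{it}$ be the restriction of $\nu_{i-1,t}$ to its active atoms, let $D_{it}=D_{\sigma_{it},\mu_i}$, and set
\begin{equation}\label{eq:update}
\nu_{i,t}(\om)=\nu_{i-1,t}(\om)+\alpha_{it}\,\sigma_{it}(\om)\,D_{it}(\om,\om_i).
\end{equation}
\end{enumerate}

By \eqref{eq:theta}, all atoms of $\pi$ are active. An update multiplies each active weight by $1+O(1/\Lambda)$ and leaves frozen weights unchanged. It preserves total mass, because $D_{it}$ is centered in its first variable. By induction, every $\nu_{i,t}$ is a diffuse probability measure, so the scheme is well defined.

Write $\EE_{i-1}$ for expectation given $\om_1,\dots,\om_{i-1}$. Since $D_{it}$ is centered in its second variable, $\nu_{i,t}(\om)$ is a martingale in $i$. In particular $\EE\mu_t=\pi$. We also put
\[
\xi_i=z_{\om_i}-b(\mu_i),\qquad \Gamma_i=\EE_{i-1}\xi_i\xi_i^T\preceq C(\mu_i),\qquad f_{it}=f_{\sigma_{it},\mu_i}.
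\]

The next three lemmas show that the second moments of these measures barely move, that little mass freezes, and that the means consequently follow the draws linearly.

\begin{lemma}\label{lem:cov}
For $0\le i<t\le K$ we have $\EE\|C(\nu_{i,t})-C(\pi)\|_F^2=O(k^{-1}\Lambda^{-10})$.
\end{lemma}

\begin{proof}
Consider one step, and write $\sigma=\sigma_{it}$. By \eqref{eq:D} and \eqref{eq:update}, the increment of $C(\nu_{i,t})$ is $\alpha_{it}(X+Y)$, where
\[
X=\sum_\om\sigma(\om)\ip{z_\om}{\xi_i}z_\om z_\om^T,\qquad
Y=\sum_\om\sigma(\om)f_{it}(\om,\om_i)z_\om z_\om^T .
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:diffuse},
\begin{align*}
\EE_{i-1}\|X\|_F^2&=\sum_{\om,\om'}\sigma(\om)\sigma(\om')\,g(\om,\om')^2\;z_\om^T\Gamma_iz_{\om'}\\
&\le\Big(\sum_{\om,\om'}\sigma(\om)\sigma(\om')g(\om,\om')^4\Big)^{1/2}
\Big(\tr\big(\Gamma_iC(\sigma)\Gamma_iC(\sigma)\big)\Big)^{1/2}\\
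&\le O(\theta^{1/2})\,\|\Gamma_i\|\,\|C(\sigma)\|_F=O(k^{-2}\Lambda^{-12}).
\end{align*}
Expanding $\|Y\|_F^2$ and using $uv\le(u^2+v^2)/2$ gives
\[
\|Y\|_F^2\le\sum_\om\sigma(\om)f_{it}(\om,\om_i)^2\;z_\om^TC(\sigma)z_\om ,
\]
so $\EE_{i-1}\|Y\|_F^2=O(\theta/k)$. Martingale increments are orthogonal, there are $O(k)$ of them, and $\alpha_{it}^2=O(\Lambda^2)$. The lemma follows.
\end{proof}

The following lemma is where the condition $\beta^2<2\gamma$ enters.

\begin{lemma}\label{lem:frozen}
For $0\le i<t\le K$, the expected total weight of the frozen atoms of $\nu_{i,t}$ is $O(\Lambda^{-4})$.
\end{lemma}

\begin{proof}
The frozen weight is nondecreasing in $i$, so it suffices to treat $\mu_t$. Since $\beta^2<2\gamma$, there is a fixed $\e\in(0,1/5)$ such that, for large $n$,
\begin{equation}\label{eq:budget}
\sum_{i<t}\alpha_{it}^2\le n^2\beta^2/k\le2(1-5\e)n\Lambda .
\end{equation}
Let $q_i(\om)=\alpha_{it}^2\,\EE_{i-1}D_{it}(\om,\om_i)^2$ if $\om$ is active in $\nu_{i-1,t}$, and $q_i(\om)=0$ otherwise. Put $Q(\om)=\sum_{i<t}q_i(\om)$ and $Q_0=2(1-3\e)\Lambda$. We treat the atoms with $Q(\om)\le Q_0$ and those with $Q(\om)>Q_0$ separately.

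For sufficiently small $|u|$ we have $(1+u)^{1+\e}\le1+(1+\e)u+\frac12\e(1+2\e)u^2$. Hence
\[
\nu_{i,t}(\om)^{1+\e}\exp\Big(-\tfrac12\e(1+2\e)\sum_{l\le i}q_l(\om)\Big)
\]
is a supermartingale in $i$, with initial value $|\Omega|^{-1-\e}$. A frozen atom satisfies $\mu_t(\om)\le\theta^{-\e}\mu_t(\om)^{1+\e}$. Using \eqref{eq:theta} and $(1+2\e)(1-3\e)\le1-\e$, we obtain
\begin{equation}\label{eq:smallQ}
\EE\sum_\om\mu_t(\om)1_{\{\mu_t(\om)>\theta,\ Q(\om)\le Q_0\}}
\le(|\Omega|\theta)^{-\e}e^{\e(1+2\e)Q_0/2}\le e^{-(\e^2-o(1))\Lambda}.
\end{equation}

For the remaining atoms, let $|Z|=(Z^2)^{1/2}$ for a symmetric matrix $Z$. If $\om$ is active in $\nu_{i-1,t}$, put
\[
d_i(\om)=2\,z_\om^T\,|C(\mu_i)-C(\pi)|\,z_\om+(1+1/\e)\,\EE_{i-1}f_{it}(\om,\om_i)^2 ,
\]
and put $d_i(\om)=0$ otherwise. Apply $(u+v)^2\le(1+\e)u^2+(1+1/\e)v^2$ to \eqref{eq:D}, and recall that $z_\om^TC(\pi)z_\om\le1/n$. This gives $q_i(\om)\le\alpha_{it}^2\big((1+\e)/n+d_i(\om)\big)$. By \eqref{eq:budget},
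\begin{equation}\label{eq:Q}
Q(\om)\le2(1-4\e)\Lambda+\sum_{i<t}\alpha_{it}^2d_i(\om).
\end{equation}
The function $d_i$ is determined before the $i$th draw, and $\EE_{i-1}\mu_t=\nu_{i-1,t}$. So by \eqref{eq:op}, \eqref{eq:D} and Lemma~\ref{lem:cov},
\begin{align*}
\EE\sum_\om\mu_t(\om)d_i(\om)&=\EE\sum_\om\sigma_{it}(\om)d_i(\om)\\
&\le2\,\EE\big[\|C(\sigma_{it})\|_F\,\|C(\mu_i)-C(\pi)\|_F\big]+O(\theta)=O(k^{-1}\Lambda^{-5}).
\end{align*}
The last sum in \eqref{eq:Q} therefore has expected $\mu_t$-average $O(\Lambda^{-3})$. It exceeds $2\e\Lambda$ whenever $Q(\om)>Q_0$. Markov's inequality gives $\EE\mu_t(\{Q>Q_0\})=O(\Lambda^{-4})$. Together with \eqref{eq:smallQ}, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:mean}
For each $t\le K$,
\[
b(\mu_t)=\sum_{i<t}V_{it}(\xi_i+r_{it}),
\]
where the $r_{it}$ are martingale differences in $i$ and $\EE\|M^{1/2}r_{it}\|^2\le4\eta$.
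\end{lemma}

\begin{proof}
Let $F=I-nC(\pi)$. By \eqref{eq:D} and \eqref{eq:update}, the identity holds with
\[
r_{it}=-F\xi_i+n\big(C(\sigma_{it})-C(\pi)\big)\xi_i+n\sum_\om\sigma_{it}(\om)f_{it}(\om,\om_i)z_\om .
\]
Each of the three terms has conditional mean zero. We bound their mean squares after multiplication by $M^{1/2}$.

For the first term, $0\preceq F\preceq I$. The columns of $A$ are unit vectors, so $\tr(MC(\pi))=1$ and $\tr(MF)\le3\eta n$. Also $\EE\Gamma_i\preceq\EE C(\mu_i)=C(\pi)\preceq I/n$. Hence
\[
\EE\|M^{1/2}F\xi_i\|^2\le\tr(MF^2)/n\le3\eta .
\]

For the second term, $\sigma_{it}$ is $\nu_{i-1,t}$ with its frozen part removed. Lemmas~\ref{lem:cov} and~\ref{lem:frozen}, with \eqref{eq:op} applied to the frozen part, give $\EE\|C(\sigma_{it})-C(\pi)\|_F^2=O(k^{-1}\Lambda^{-4})$. Since $\|\Gamma_i\|=O(1/k)$, the mean square of this term is at most
\[
n^2\,\|M\|\cdot O(k^{-1})\cdot O(k^{-1}\Lambda^{-4})=O(\Lambda^{-1}).
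\]

By \eqref{eq:synth} and \eqref{eq:D}, the third term has mean square $n^2\|M\|\cdot O(\theta/k)=O(\Lambda^{-21})$. The triangle inequality in $L^2$ completes the proof for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
The vectors $\zeta_i=M^{1/2}\xi_i$ are martingale differences, and
\[
\EE\|\zeta_i\|^2=1-\EE\|M^{1/2}b(\mu_i)\|^2=1-O(\Lambda/k).
\]
Since $a_{\om_t}=\zeta_t+M^{1/2}b(\mu_t)$, Lemma~\ref{lem:mean} gives
\[
Ax=\sum_tc_ta_{\om_t}=\sum_i\big((I+V)c\big)_i\,\zeta_i+\sum_tc_t\sum_{i<t}V_{it}M^{1/2}r_{it}.
\]
By orthogonality, the first sum has $L^2$ norm $(1-o(1))\|(I+V)c\|$, and $\|(I+V)c\|=O(\sqrt k)$. Each inner sum in the last term has $L^2$ norm at most $2\beta\sqrt{\eta/k}$. So the last term has $L^2$ norm at most $2\beta T\|c\|_\infty\sqrt{\eta k}$.

Each $\mu_t$ is diffuse, so $\Prob(j_i=j_t)\le4\theta$ for $i<t$. The expected number of coinciding pairs is thus at most $2\theta K^2=o(k)$.

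These estimates hold for every fixed $\eta$ once $n$ is large. Letting $\eta\to0$ sufficiently slowly gives \eqref{eq:model}.
\end{proof}

\subsubsection{Choosing the triangular model}

We now take each column of $V$ parallel to the current partial sum. The remaining freedom is a scalar control. Fix $0<\beta<\sqrt{2\gamma}$, numbers $0<s_0<1\le T$, and a bounded piecewise continuous function $w:[s_0,T]\to\RR$. Define
\begin{equation}\label{eq:phi}
\phi(s)=\sqrt{s_0}\,\exp\int_{s_0}^s\Big(\beta w+\frac{w^2}2\Big),\qquad
\chi(s)=\begin{cases}1,&0\le s\le s_0,\\ w(s)\phi(s),&s_0<s\le T.\end{cases}
\end{equation}

\begin{lemma}\label{lem:control}
Let $A$ be as in Proposition~\ref{prop:model}. There are a random $\lfloor Tk\rfloor$-sparse vector $x$ and a random set $S$ of at most $k$ indices such that
\begin{gather*}
\frac{\EE\|Ax\|^2}k\to\phi(T)^2,\qquad \frac{\EE\|x\|^2}k\to\int_0^T\chi^2,\\
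\liminf\frac{\EE\|x_S\|_1}k\ge\int_0^1|\chi|,\qquad \limsup\frac{\EE\|x_{S^c}\|_1}k\le\int_1^T|\chi| .
\end{gather*}
\end{lemma}

\begin{proof}
We define the entries $c_t$ and the columns $V_t$ of $V$ recursively, writing $y_t=\sum_{i\le t}c_i(e_i+V_i)\in\RR^K$. For $t\le s_0k$ let $c_t=1$ and $V_t=0$. For larger $t$ let $w_t=w(t/k)$ and
\[
V_t=\frac\beta{\sqrt k}\,\frac{y_{t-1}}{\|y_{t-1}\|},\qquad c_t=\frac{w_t\|y_{t-1}\|}{\sqrt k}.
\]
Then $y_t$ is supported on the first $t$ coordinates, so $V$ is strictly upper triangular. Moreover $y_K=(I+V)c$, and for $t>s_0k$,
\[
y_t=\Big(1+\frac{\beta w_t}k\Big)y_{t-1}+c_te_t,\qquad
\|y_t\|^2=\Big(1+\frac{2\beta w_t+w_t^2}k+O(k^{-2})\Big)\|y_{t-1}\|^2 .
\]
It follows that $\|y_t\|/\sqrt k=\phi(t/k)+o(1)$ and $c_t=\chi(t/k)+o(1)$, uniformly in $t>s_0k$. The entries of $y_t$ are $O(1)$, so those of $V$ are $O(1/k)$.

Take $x$ from Proposition~\ref{prop:model} and let $S=\{j_1,\dots,j_k\}$. The first limit is \eqref{eq:model}. If $Z$ is the number of pairs $i<t$ with $j_i=j_t$, then
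\[
\|x\|^2=\sum_tc_t^2+O(Z),\qquad \|x_S\|_1\ge\sum_{t\le k}|c_t|-O(Z),\qquad \|x_{S^c}\|_1\le\sum_{t>k}|c_t| .
\]
Since $\EE Z=o(k)$, the other three statements follow by convergence of Riemann sums.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the first assertion fails, then it fails along a subsequence on which $\lmax(A)$ is bounded. So for both assertions we may assume that $\lmax(A)=O(1)$.

Take $T=1$ and $s_0<1/2$, and let $\lambda(s)=\phi(s)^2/\int_0^s\chi^2$. The vector $x$ of Lemma~\ref{lem:control} is always $k$-sparse. Hence $\lmin(A)\,\EE\|x\|^2\le\EE\|Ax\|^2\le\lmax(A)\,\EE\|x\|^2$, and for every control $w$,
\begin{equation}\label{eq:sandwich}
\limsup\lmin(A)\le\lambda(1)\le\liminf\lmax(A).
\end{equation}
From \eqref{eq:phi}, $\lambda(s_0)=1$ and
\begin{equation}\label{eq:ode}
\lambda'=\lambda\big(2\beta w-(\lambda-1)w^2\big).
\end{equation}
On $[s_0,2s_0]$ take $w\equiv1$ or $w\equiv-1$. The equation is then autonomous and $\lambda'(s_0)=\pm2\beta$, so $\lambda(2s_0)>1$ or $\lambda(2s_0)<1$, respectively.

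On $(2s_0,1]$ use the feedback $w=\beta/(\lambda-1)$. Then \eqref{eq:ode} becomes $\lambda'=\beta^2\lambda/(\lambda-1)$, that is,
\[
\frac d{ds}\,\psi(\lambda(s))=\frac{\beta^2}2 .
\]
The solution exists on the whole interval and moves away from $1$, so this $w$ is bounded and continuous there. We obtain $\psi(\lambda(1))\ge(1-2s_0)\beta^2/2$, with $\lambda(1)$ on whichever side of $1$ we chose. Now let $s_0\to0$ and $\beta^2\to2\gamma$ in \eqref{eq:sandwich}.
\end{proof}

\subsection{Proofs of Corollaries \ref{cor:rows} and \ref{cor:bct}}

Unequal column norms are removed by the pigeonhole principle.

\begin{lemma}\label{lem:pigeon}
Let $(k,n,N)$ have load $\gamma$, and let the column norms of $A$ lie in a fixed compact subinterval of $(0,\infty)$. Then $A$ has $N'$ columns whose norms lie in a single interval $[b,(1+1/\Lambda)b]$, where $(k,n,N')$ also has load $\gamma$.
\end{lemma}

\begin{proof}
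The range of the norms is covered by $O(\Lambda)$ such intervals. The most populated one has $\Lambda-O(\log\Lambda)\le\log(N'/k)\le\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rows}]
A nonzero matrix can be rescaled to have $R_k\le R$ exactly when $\lmax\le\kappa\lmin$. At any load $\gamma<\gamma^*(R)$, Proposition~\ref{prop:gauss} supplies such a matrix. This is the upper bound on $n^*$.

If the lower bound fails, then along a subsequence there are matrices with $R_k\le R$ and $k\Lambda/n\ge\gamma$, for some fixed $\gamma>\gamma^*(R)$. By adding zero rows we may assume that the load is $\gamma$. Apply Lemma~\ref{lem:pigeon} and normalize the selected columns. The resulting matrices have unit columns, bounded $\lmax$, and $\lmax/\lmin\le\kappa+o(1)$. Theorem~\ref{thm:main} gives $\lambda_+(\gamma)/\lambda_-(\gamma)\le\kappa$, which contradicts $\gamma>\gamma^*(R)$.
\end{proof}

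\begin{proof}[Proof of Corollary \ref{cor:bct}]
Let $H$ be the binary entropy function. By the definitions in \cite{BCT}, $1-\mathcal L(\delta,\rho)$ is the root $\lambda\le1-\rho$ of the first equation below, and $1+\mathcal U(\delta,\rho)$ is at most the root $\lambda\ge1+\rho$ of the second:
\begin{align*}
H(\rho)+\tfrac12\big[(1-\rho)\log\lambda+1-\rho+\rho\log\rho-\lambda\big]+H(\rho\delta)/\delta&=0,\\
\tfrac12\big[(1+\rho)\log\lambda+1+\rho-\rho\log\rho-\lambda\big]+H(\rho\delta)/\delta&=0 .
\end{align*}
Both left sides are monotone in $\lambda$ on these ranges. As $\delta\to0$ with $\rho=\gamma/\log(1/\delta)$, both converge to $\gamma-\psi(\lambda)$. The roots therefore converge to $\lambda_-(\gamma)$ and $\lambda_+(\gamma)$.

Suppose the corollary failed for a sequence of values $\delta\to0$. For each of them choose a counterexample with $n$ sufficiently large. Since $\rho\log(1/(\rho\delta))\to\gamma$, these counterexamples form a sequence with load $\gamma$. A subsequence then contradicts Theorem~\ref{thm:main}.
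\end{proof}

\subsection{Proof of Theorem \ref{thm:small}}

The proof combines the trace bound with the counting argument of K\H ov\'ari, S\'os and Tur\'an \cite{KST}. Let $R_k(A)\le R$, and assume that $n\le N/20$, since otherwise there is nothing to prove. Put $G=A^TA$, $m=\lfloor k/2\rfloor$ and $\tau=nR^2/m$. We must show that $\tau\ge c\min\{k,\Lambda\}$.

For disjoint sets $S,S'$ of size at most $m$, the RIP gives $\|G_{S,S'}\|\le R$. In each row of $G$, therefore, fewer than $m$ off-diagonal entries exceed $R/\sqrt m$ in absolute value, and their squares sum to at most $1/4$. The diagonal entries lie in $[1/2,3/2]$, so $\|G\|_F^2\ge(\tr G)^2/n\ge N^2/(4n)$.

Let $X_{ij}=nG_{ij}^2$ if $i\ne j$ and $|G_{ij}|\le R/\sqrt m$, and let $X_{ij}=0$ otherwise. Then $0\le X_{ij}\le\tau$, and the average of $X_{ij}$ over all $N^2$ pairs is at least $\frac14-\frac{5n}{2N}\ge\frac18$. Since $\int_{1/16}^\infty(16h)^{-2}\,dh=1/16$, there is $h\in[1/16,\tau]$ such that $X_{ij}>h$ for at least a fraction $p:=(16h)^{-2}$ of the pairs.

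Let $s=\lceil\tau/h\rceil$, so that $s\le2\tau/h$. If $s>m$, then $\tau\ge m/32$. If $s>pN$, then $N\le512\tau^2$. In both cases we are done, so assume that $s\le\min\{m,pN\}$.

Fix a set $S$ of $s$ rows and signs $\e_i$ for $i\in S$. Fewer than $m$ columns $j\notin S$ can satisfy $\e_iG_{ij}>\sqrt{h/n}$ for all $i\in S$. Otherwise some block would have $\|G_{S,S'}\|>\sqrt{smh/n}\ge R$. Let $d_j$ be the number of $i$ with $X_{ij}>h$. By convexity and double counting,
\[
N\Big(\frac{pN}s\Big)^s\le\sum_j\binom{d_j}s\le m\,2^s\binom Ns\le m\Big(\frac{2eN}s\Big)^s .
\]
Hence $\Lambda\le s\log(2e/p)\le(2\tau/h)\log(512eh^2)$. The right side is $O(\tau)$ because $h\ge1/16$. \qed

\section{Undersampling Theorems for Arbitrary Matrices}\label{sec:under}

We now turn to the decoder
\begin{equation}\label{eq:l1}
\min_z\|z\|_1\quad\text{subject to}\quad\|Az-y\|\le\e .
\end{equation}
The question in the title of \cite{BCT} is how many measurements are wasted by analyzing this decoder through the RIP. A loss could come from the estimates of the RIP constants, from the choice of matrix, or from the passage from the RIP to recovery. Corollary~\ref{cor:rows} removes the first two sources, so the third can now be measured.

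\subsection{The number of measurements required by RIP criteria}

We use the following sharp criterion.

\begin{theorem}[Cai and Zhang \cite{CZ}]\label{thm:CZ}
Let $t\ge4/3$. If $R_{\lceil tk\rceil}(A)<\sqrt{1-1/t}$, then \eqref{eq:l1} with $\e=0$ recovers every $k$-sparse $x$ from $y=Ax$. For any larger constant in place of $\sqrt{1-1/t}$, this statement fails when $k$ is large.
\end{theorem}

Applying Corollary~\ref{cor:rows} at order $\lceil tk\rceil$, and using the continuity of $\gamma^*$, gives the exact cost of this criterion.

\begin{corollary}\label{cor:CZ}
Fix $t\ge4/3$ and let $(k,N)$ be admissible. The least number of rows of a matrix that satisfies the hypothesis of Theorem~\ref{thm:CZ} is
\[
\frac{t+o(1)}{\gamma^*\big(\sqrt{1-1/t}\big)}\;k\log(N/k).
\]
\end{corollary}

The coefficient is about $10.73$ at $t=2$ and $9.77$ at $t=3$. Numerical evaluation places its minimum near $t=3$. The criterion of Foucart and Lai \cite{FL}, which is the one used in \cite{BCT}, reads $\lambda^{\max}_{2k}/\lambda^{\min}_{2k}<4\sqrt2-3$. For that criterion the same calculation gives about $34.0$.

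\subsection{Comparison with the limits of $\ell^1$-minimization}

We compare these numbers with what the decoder can do when no particular method of analysis is imposed. We ask only that noise be amplified by a bounded factor, measured in a way that does not depend on the scale of $A$.

\begin{definition}[Stable equivalence]
A nonzero matrix $A$ has \emph{stable equivalence} of order $k$ with constant $D$ if, whenever $x$ is $k$-sparse and $\|Ax-y\|\le\e$, every solution $\hat x$ of \eqref{eq:l1} satisfies
\[
\sqrt{\lmax(A)}\;\|\hat x-x\|\le D\e .
\]
\end{definition}

\begin{theorem}\label{thm:l1}
Let $(k,n,N)$ have load $\gamma$.
\begin{enumerate}
\item[(i)] If $\gamma>\log2-\frac12$, then for every fixed $D$ and all large $n$, no $n\times N$ matrix has stable equivalence of order $k$ with constant $D$.
\item[(ii)] If $\gamma<1/(2e)$, there is $D=D(\gamma)$ such that a Gaussian matrix has stable equivalence of order $k$ with constant $D$, with probability tending to one.
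\end{enumerate}
\end{theorem}

Here $1/(\log2-\frac12)=5.177\ldots$ and $2e=5.436\ldots$. Part (i) is the new statement. The lower bound of \cite{FPRU}, which does not assume stability, has coefficient $1/(2\log9)\approx0.23$. The constant $2e$ for exact recovery is due to Donoho and Tanner \cite{DT}. We prove (ii) so that both bounds refer to the same property, using the exponential form of Gordon's comparison employed by Stojnic \cite{Stojnic}.

\begin{proof}[Proof of (i)]
Suppose such matrices exist along a subsequence, and scale them so that $\lmax(A)=1$. Taking $x=e_j$, $y=Ax$ and $\e=\|a_j\|$ gives $\hat x=0$. So all column norms lie in $[1/D,1]$.

Next let $h\in\RR^N$ and $|S|\le k$, and take $x=h_S$, $y=Ax$ and $\e=\|Ah\|$. The vector $-h_{S^c}$ is feasible, so $\|\hat x\|_1\le\|h_{S^c}\|_1$. Therefore
\[
\|h_S\|_1-\|h_{S^c}\|_1\le\|(x-\hat x)_S\|_1\le D\sqrt k\,\|Ah\| .
\]
Let $A'$ consist of the columns given by Lemma~\ref{lem:pigeon}, normalized. Then $\lmax(A')\le D^2$. Substituting $h_j=x_j/\|a_j\|$ on these columns shows that, for all $x\in\RR^{N'}$ and $|S|\le k$,
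\begin{equation}\label{eq:nsp}
(1+1/\Lambda)^{-1}\|x_S\|_1-\|x_{S^c}\|_1\le D\sqrt k\,\|A'x\| .
\end{equation}
Apply Lemma~\ref{lem:control} to $A'$ and take expectations in \eqref{eq:nsp}. For every control $w$ we obtain
\begin{equation}\label{eq:nsplimit}
\int_0^1|\chi|-\int_1^T|\chi|\le D\,\phi(T).
\end{equation}
We construct a control that violates this inequality.

Choose $\beta$ and $s_0$ with $(1-s_0)\beta^2/2>\log2-\frac12$. Write $w=-p$ with $p>0$, and let $u(s)=\beta\int_0^s|\chi|\big/\phi(s)$. By \eqref{eq:phi}, $u(s_0)=\beta\sqrt{s_0}>0$ and
\[
u'=\beta p(1+u)-up^2/2 .
\]
On $[s_0,1]$ use the feedback $p=\beta(1+u)/u$. Then $u'=\beta^2(1+u)^2/(2u)$, that is,
\[
\frac d{ds}\Big(\log(1+u)-\frac u{1+u}\Big)=\frac{\beta^2}2 .
\]
The function in parentheses increases from $0$ to $\infty$ on $u>0$, and it equals $\log2-\frac12$ at $u=1$. So the solution exists on $[s_0,1]$, the control is bounded, and $u(1)>1$. In other words, $\int_0^1|\chi|>\phi(1)/\beta$.

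On $(1,T]$ take $p\in(0,\beta)$ constant and so small that
\[
\Delta:=\int_0^1|\chi|-\frac{\phi(1)}{\beta-p/2}>0 .
\]
Then $\phi(s)=\phi(1)e^{-p(\beta-p/2)(s-1)}$, and $\int_1^T|\chi|=p\int_1^T\phi\le\phi(1)/(\beta-p/2)$. The left side of \eqref{eq:nsplimit} is thus at least $\Delta$ for every $T$. The right side tends to zero as $T\to\infty$. A sufficiently large fixed $T$ gives the contradiction.
\end{proof}

\begin{proof}[Proof of (ii)]
For a set $S$ of size $k$ and signs $s\in\{\pm1\}^S$, let $\mathcal H$ be the set of unit vectors $h$ with $\ip s{h_S}+\|h_{S^c}\|_1\le0$. Since $\|\hat x\|_1\le\|x\|_1$, the error $\hat x-x$ is a nonnegative multiple of a vector in one of these $e^{(\gamma+o(1))n}$ sets. Also $\|A(\hat x-x)\|\le2\e$. By Proposition~\ref{prop:gauss}, it suffices to bound $\|Ah\|$ below by a positive constant on all of the sets $\mathcal H$.

Fix one such set. Let $g_0\in\RR$, $g\in\RR^n$ and $g'\in\RR^N$ be standard Gaussians, independent of each other and of $A$. Put
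\[
X=\sqrt n\,\min_{h\in\mathcal H}\|Ah\|,\qquad Y=\max_{h\in\mathcal H}\ip{g'}h .
\]
If $v_S=s$ and $\|v\|_\infty\le1$, then $\ip vh\le0$ on $\mathcal H$, so $Y\le\|g'-\tau v\|$ for every $\tau\ge0$. Minimizing over $v$ and taking $\tau^2=2\Lambda$ gives
\[
(\EE Y)^2\le k(1+\tau^2)+N\,\EE(|g_0|-\tau)_+^2\le k(1+\tau^2)+Ne^{-\tau^2/2}=(2\gamma+o(1))n .
\]

Gordon's comparison theorem \cite{Gordon} states that $\Prob(X+g_0\ge t)\ge\Prob(\|g\|-Y\ge t)$ for all real $t$. Since $Y$ is a $1$-Lipschitz function of $g'$, Gaussian concentration gives $\EE e^{bY}\le e^{b\EE Y+b^2/2}$ for $b>0$. Combining these facts and cancelling $\EE e^{-bg_0}=e^{b^2/2}$, we get
\[
\EE e^{-bX}\le e^{b\EE Y}\,\EE e^{-b\|g\|}.
\]

The hypothesis $\gamma<1/(2e)$ says that $\psi(2\gamma)>\gamma$. Choose $r\in(\sqrt{2\gamma},1)$ with $\psi(r^2)>\gamma$, and put $b=(1/r-r)\sqrt n$. The density of $\|g\|/\sqrt n$ at $u>0$ is proportional to $u^{-1}e^{-n\psi(u^2)}$, and the convex function $(1/r-r)u+\psi(u^2)$ is least at $u=r$. So Laplace's method gives $\EE e^{-b\|g\|}=e^{-br\sqrt n-n\psi(r^2)+o(n)}$. By Markov's inequality,
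\[
\Prob\big(X\le r\sqrt n-\EE Y\big)\le e^{-n\psi(r^2)+o(n)} .
\]
A union bound shows that, with probability tending to one, $\|Ah\|\ge r-\sqrt{2\gamma}-o(1)$ on all of the sets $\mathcal H$.
\end{proof}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|}
\hline
Requirement on the matrix & Least $n/(k\log(N/k))$ over all matrices\\
\hline\hline
RIP criterion of Foucart and Lai & $34.0$\\
RIP criterion of Cai and Zhang, $t=2$ & $10.73$\\
RIP criterion of Cai and Zhang, $t=3$ & $9.77$\\
Stable equivalence & between $5.17$ and $5.44$\\
\hline
\end{tabular}
\caption{Undersampling limits in the asymptotic of Definition~\ref{def:load}.}\label{tab:compare}
\end{table}

Table~\ref{tab:compare} collects the results. No design saves as much as five percent of the $2ek\log(N/k)$ measurements that suffice for Gaussian matrices. The sharp RIP criterion at $t=3$, applied to the best possible matrix, requires between $1.79$ and $1.89$ times as many measurements as the decoder needs.

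\subsection{Further Considerations}

\subsubsection{The range of the asymptotic}
Theorem~\ref{thm:main} does not determine the optimal constants at a fixed ratio $\delta=n/N$. Gaussian matrices cannot be optimal for every $\delta$, as orthogonal matrices show at $\delta=1$. We have not optimized the exponent $24$ in Definition~\ref{def:load}. In view of Theorem~\ref{thm:small} and Remark~\ref{rem:small}, the natural condition appears to be $k/\Lambda\to\infty$.

\subsubsection{Matrices with a large upper constant}
The bound on $\lmax$ is used in Lemma~\ref{lem:diffuse}, where it rules out large clusters of correlated columns, and in the bound on $\|M\|$. We do not know whether the second assertion of Theorem~\ref{thm:main} holds without it. Similarly, Theorem~\ref{thm:l1}(i) makes no claim about exact recovery with unbounded noise amplification.

\subsubsection{The remaining gap for $\ell^1$-minimization}
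For the RIP, the optimal control meets the union bound exactly. For $\ell^1$-minimization it stops at the load $\log2-\frac12$, slightly above $1/(2e)$. Whether some matrix has stable equivalence at a load between these two values remains open.

\end{document}
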